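\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\R}{\mathbb R}
\renewcommand{\S}{\mathbb S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\dv}{div}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}

\begin{document}
\title{Lawson surfaces of high genus have least area in every codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Lawson surfaces $\xi_{1,g}\subset\S^3$ have area less than $8\pi$, and are conjectured to have the least area among closed orientable minimal surfaces of genus $g$ in spheres of any dimension. In this paper we show that a closed orientable minimal surface in $\S^n$ of area less than $8\pi$ lies in a great $3$-sphere once its genus exceeds a constant independent of $n$. Together with the recent solution of the Willmore problem in $\S^3$ for large genus, this proves the least area conjecture, with uniqueness, for all large $g$ and in every codimension.
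\end{abstract}
\maketitle

\section*{Introduction}

The closed embedded minimal surfaces $\xi_{1,g}\subset\S^3$ were found in 1970 by Lawson \cite{Lawson}, who obtained them from a Plateau solution by repeated reflection. Kusner \cite{Kusner} showed that their area is less than $8\pi$ and conjectured that they are optimal in their genus. As stated in \cite[Conjecture 1.1]{KW}, the conjecture has two parts, both in arbitrary codimension: $\xi_{1,g}$ has the least area among closed orientable minimal surfaces of genus $g$ in $\S^n$, and it minimizes the Willmore energy among all closed orientable surfaces of that genus.

The conjectured minimum is well understood. Using integrable systems, Heller, Heller and Traizet \cite{HHT} found
\[\Area(\xi_{1,g})=8\pi\left(1-\tfrac{\log 2}{2g+2}+O(g^{-3})\right).\]
Heller and Heller \cite{HH1} continued the underlying Fuchsian potentials analytically to every genus, and the area is increasing in $g$ by \cite{CHHT}. Lower bounds are harder. The Willmore problem for tori was solved by Marques and Neves \cite{MN} in $\S^3$ and by Ni and Wang \cite{NW} in $\S^n$. The least Willmore energy tends to $8\pi$ with the genus \cite{KLS}, and $\xi_{1,g}$ is a minimizer locally \cite{KW} and under symmetry assumptions \cite{KLW}. Very recently Heller and Heller \cite{HH2} proved that for large $g$ it is the unique Willmore minimizer in $\S^3$.

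Their proof rests on Bi's theorem \cite{Bi} that a connected embedded minimal surface in $\R^3$ of density two at infinity is a catenoid or a Scherk surface. That theorem uses Alexandrov reflection, which is not available in higher codimension. There are also more ways to degenerate. Minimal surfaces of area close to $8\pi$ might resemble two spheres meeting in two points, or four hemispheres pointing to the vertices of a tetrahedron, or a branched double cover of a sphere. We show that none of these produces new surfaces of high genus:

\begin{quote}
\emph{There is $g_0$ such that, for every $n$, a closed orientable minimal surface in $\S^n$ of genus $g\ge g_0$ and area less than $8\pi$ lies in a great $3$-sphere. Consequently, for large $g$, the Lawson surface $\xi_{1,g}$ is the unique closed orientable minimal surface of genus $g$ and least area in $\S^n$.}
\end{quote}

These are Theorems \ref{reduction} and \ref{least}. Some condition on the genus is needed in the first statement, as the equilateral torus in $\S^5$ has area $4\pi^2/\sqrt3<8\pi$. In $\S^3$ itself there are many minimal surfaces below $8\pi$, see \cite{KKMS}. Our $g_0$ is not explicit, and the Willmore part of the conjecture in higher codimension is not settled here.

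The idea is to study the space of coordinate functions as a whole, so that a coordinate of very small amplitude counts as much as any other. Section \ref{sec:double} bounds the genus near branched double covers and near transverse spheres. In the remaining cases a fifth coordinate forces one of two limits for this space (Section \ref{sec:coord}). In both, the orientation of the surface is then detected by coordinate functions, and Stokes' theorem leads to a contradiction (Sections \ref{sec:pair} and \ref{sec:four}).

The frequency argument goes back to Almgren \cite{Alm}; see \cite{BMW,KMW} for stationary varifolds near multiple planes. Comparing area with the degree of a map to $\S^2$ is in the spirit of \cite{LY}. The blow-up along an axis, with its non-concentration estimate, follows the scheme of Simon \cite{Simon}, and related estimates in codimension one appear in \cite{Bi,HH2}.

\section{Minimal surfaces of area below $8\pi$}\label{sec:prelim}

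Throughout, $\Sigma\subset\S^n$ is a closed connected oriented minimal surface with area $|\Sigma|<8\pi$. It is embedded, even if branch points are allowed \cite{LY}. Integrals without a domain are over $\Sigma$, and $\|\cdot\|$ is the $L^2$ norm. Constants in $\lesssim$ and $\approx$ are uniform along the sequences considered. We pass to subsequences freely and often drop the index.

\subsection{Coordinate functions and monotonicity}
Let $\cL$ be the space of linear functions restricted to $\Sigma$. They satisfy $\Delta f=-2f$. Hence the Wronskians $f\,dg-g\,df$ are coclosed, and
\begin{equation}\label{flux}
\int_{|f|<t}|\nabla f|^2\le 2t\int|f|.
\end{equation}
By \cite{MS} we have $\|f\|_{L^4}\lesssim\|f\|_{H^1}$ for all functions, and $\sup_{B_\rho}|f|\lesssim\rho^{-1}\|f\|_{L^2(B_{2\rho})}$ for $f\in\cL$, with constants independent of $n$. In particular $\dim\cL$ is bounded by an absolute constant.

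Let $a^\perp$ denote the component of $a\in\R^{n+1}$ normal to the cone over $\Sigma$. For $p\in\S^n$ put $t=p\cdot x=\cos\rho$ and $s=\log\tan(\rho/2)$. In the induced metric divided by $\sin^2\rho$ we have
\[1-|\nabla s|^2=\beta:=|p^\perp|^2/\sin^2\rho,\qquad \Delta s=2t\beta.\]
We write $\oint$ for integrals over $\Sigma\cap\partial B_\rho(p)$ in this metric, and a prime for $d/ds$. The \emph{deficit} $\delta=\delta(p,\rho)$ and its derivative are
\[\delta=4\pi-\oint|\nabla s|=4\pi-\frac{2}{\sin^2\rho}\int_{B_\rho}t,\qquad \delta'=-2t\tau,\qquad \tau=\oint\frac{\beta}{|\nabla s|}.\]
Integrating $\Delta\log(1+|t|)$ gives $|\Sigma|=8\pi-2\delta(p,\frac\pi2)+\int|p^\perp|^2/(1+|t|)^2$. Therefore
\begin{equation}\label{LiYau}
\int|p^\perp|^2\le8\,\delta(p,\rho)\qquad\text{for }\rho\le\tfrac\pi2.
\end{equation}

Let $L\ni p$ be a $3$-dimensional subspace, $u$ the component of $x$ orthogonal to $L$, and $M=\sup_{B_\rho(p)}|u|/\sin\rho$. Suppose that at scale $\rho$ the surface is close to $L\cap\S^n$ with multiplicity two. By Almgren's Lipschitz approximation \cite[Chapter 3]{Alm}, applied to the cone, the projection of $\Sigma\cap B_{\rho/2}(p)$ to this sphere is two-to-one after removing sets of area $O(M^2\rho^2)$ from both. Hence
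\begin{equation}\label{height}
\delta(p,\rho)\lesssim M^2.
\end{equation}

\subsection{Limits}
By \cite{Allard,White}, limits of our surfaces and of their rescalings are stationary integral varifolds and cycles modulo two. Their density ratios are at most two. An even number of arcs meets at each vertex of the link of a tangent cone, so a tangent cone of density less than two is a plane. Thus \emph{a limit in $\R^n$ either is smooth, with smooth convergence, or is a cone about a point of density two.}

\begin{lemma}\label{types}
If the genus of $\Sigma_k\subset\S^n$ tends to infinity, a subsequence converges to one of the following:
\begin{enumerate}
\item[I.] two great spheres meeting only in two points $\pm p$;
\item[II.] four distinct great hemispheres with a common boundary circle, whose inner unit conormals $n_i$ sum to zero;
\item[III.] a double great sphere whose sheets have opposite orientations;
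\item[IV.] a double great sphere whose sheets have the same orientation.
\end{enumerate}
\end{lemma}
\begin{proof}
The convergence is not smooth, so the limit has a point $p$ of density two. By \eqref{LiYau} it is the suspension over $\pm p$ of a geodesic net of length $4\pi$. If the net has no point of density two, we are in type I. Otherwise apply \eqref{LiYau} at that point too. This gives four hemispheres with $\sum n_i=0$. If two of them coincide the limit is a double sphere, and as a current it has multiplicity $0$ or $\pm2$.
\end{proof}

In types III and IV let $L=L_k$ be spanned by the three leading eigenvectors of $\int x\otimes x$. We rotate so that $L=\R^3$, write $x=(X,u)$ and put $\mu=\|u\|\to0$. Then $\int u\otimes X=0$ and $\sum_{j\le3}\int|e_j^\perp|^2=3\mu^2$. By \eqref{LiYau} and \eqref{height},
\begin{equation}\label{nonzero}
u/\mu\ \text{ does not tend to zero on any open subset of }\S^2.
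\end{equation}

\begin{lemma}\label{compact}
Suppose that on an open set the surfaces, or their rescalings, converge to a smooth surface $S$ with multiplicity $Q\le2$. Let $f_k$ be vector valued functions bounded in $H^1$. Then a subsequence converges to a $Q$-valued function $\{f^i\}$, in the sense that $\int\chi(x,f_k)\to\int_S\sum_i\chi(x,f^i)$ for continuous $\chi$ with compact support in $x$ and quadratic growth. The functions $\sum_i\chi(f^i)$, for Lipschitz $\chi$, are in $H^1$. For oppositely oriented sheets the values can be labelled by the orientation, each $f^i$ is in $H^1$, and the Dirichlet integral is lower semicontinuous.
\end{lemma}
\begin{proof}
For Lipschitz $\chi\ge0$ project the measure $\chi(f_k)\,dA$ to $S$. By the first variation formula its gradient is the sum of a bounded measure and the divergence of a measure of mass $o(1)$. Such measures converge in total variation, by Allard's strong constancy lemma \cite[Lemma 4.3]{DDG}. Off a set of area $o(1)$ there are exactly $Q$ preimages, so the unordered values converge in measure. The $L^4$ bound allows quadratic growth. Projecting with orientations gives a sequence bounded in $BV$, which for opposite sheets converges to $\chi(f^1)-\chi(f^2)$. The gradient bounds follow on integrating by parts against smooth vector fields and $1$-forms.
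\end{proof}

\section{Branched double covers and transverse spheres}\label{sec:double}

\subsection{The frequency}
Assume type IV. Let $p$, $L\ni p$, $u$ and $M$ be as in \eqref{height}, with $L$ converging to the limit $3$-space. Call a scale \emph{flat} if $\rho$ and $M$ are less than a small constant $\eps_0$ and $\Sigma\cap\partial B_\rho(p)$, projected to $L$, winds twice around $p$. With $\hat u=u/\sin\rho$ and the conormal $\nu$, put
\[E=\oint|\hat u|^2|\nabla s|,\qquad w=-\frac1E\oint\hat u\cdot\partial_\nu\hat u,\qquad m=\frac\delta E,\qquad R=\frac\tau E-2wm+m^2.\]
For a small harmonic graph of degree $\alpha$, both $w$ and $m$ are close to $1-\alpha$. Since $|\partial_\nu\hat u|^2\le\beta$, we have $w^2\le\tau/E$ and
\begin{equation}\label{R}
R\ge(w-m)^2,\qquad ER\ge\oint\big|\partial_\nu\hat u+m|\nabla s|\hat u\big|^2/|\nabla s|.
\end{equation}

\begin{lemma}\label{frequency}
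At flat scales $\delta\lesssim E\approx M^2$, and $M(s+l)^2\lesssim(1+l)M(s)^2$ for $l\ge0$ as long as the radius stays small. Moreover
\begin{gather}
(\log E)'=-2w+O(\tau),\qquad tw\ge m-C(\tau+E+\rho^2),\label{growth}\\
m'\le-cR+C(E+\rho^2).\label{mono}
\end{gather}
\end{lemma}
\begin{proof}
Differentiation gives $E'=-2wE+2t\oint|\hat u|^2\beta/|\nabla s|$, so $E'\le2\sqrt{E\tau}+2\tau$. As $\int_s^{s+l}\tau\le\delta(s)\lesssim M(s)^2$, we get $E(s+l)\lesssim(1+l)M(s)^2$. The integral of $|\hat u|^2$ over an annulus is at most $\int(E+M^2\tau)\,ds$, so the mean value inequality gives the bound on $M(s+l)$. In particular $M$ is comparable at comparable scales. Next,
\begin{equation}\label{Green}
E(t-w)\sin^2\rho=\int_{B_\rho}|\nabla u|^2-2|u|^2,
\end{equation}
so $wE\le E+C\rho^2M^2$. The maximum principle for $u/t$ and the mean value inequality now give $M^2\lesssim E+(\delta+\rho^2)M^2$. Hence $E\approx M^2$, and the first part of \eqref{growth} follows.

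The second part uses the orientation. Let $N=(x-u)/|x-u|$. The Jacobian of $N$ is at most $(1-\frac12|\nabla u|^2)/(1-|u|^2)$. If $\theta$ is the angle around $p$ in $L$, then $\oint d\theta=4\pi$, and Stokes' theorem gives
\[\int_{B_\rho}t\,\frac{1-\frac12|\nabla u|^2}{(1-|u|^2)^{3/2}}\ \ge\ \int_{B_\rho}(p\cdot N)\,N^*dA=\frac{\sin^2\rho}{2}\oint\frac{1-|\hat u|^2}{1-|u|^2}\,d\theta.\]
On the level set $|d\theta|\le(1+M^2)(|\nabla s|+\beta/|\nabla s|)$. With \eqref{Green} this yields $\delta\le twE+CE(\tau+E+\rho^2)$.

Finally $m'=-2t\tau/E+2wm+O(\tau)$, and $m$ is bounded. Where $\tau/E$ exceeds a large constant, $m'\le-\tau/E\le-cR$. Elsewhere $\tau=O(E)$, and
\[m'=-2R-2m(w-m)+O(E+\rho^2).\]
Now \eqref{mono} follows from \eqref{growth}.
\end{proof}

Two consequences will be used repeatedly. First, if $m\ge\kappa>0$ at a scale where $E+\rho^2\ll\kappa^2$, then towards smaller scales $m\ge\kappa/2$ and $E$ grows geometrically, until $E$ reaches a constant $\eps(\kappa)>0$. Second, at flat scales with $\rho_k,M_k\to0$, the rescaled functions $u/(\rho_kM_k)$ converge by Lemma \ref{compact} to a nonzero two-valued function $U$ on $\R^2$. The sum of its values is harmonic. We call these functions, and the limit of $u/\mu$ on $\S^2$, \emph{linear limits}.

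A limit on $\R^2$ is \emph{conical} about $q$ if it is a constant plus a function homogeneous of degree one about $q$. The limit on $\S^2$ is conical about $q$ if its $1$-homogeneous extension to $\R^3$ is invariant under translation along $q$.

\subsection{Steep points}
A point of $\Sigma$ is \emph{steep} if its tangent plane makes an angle of at least $\frac1{10}$ with the limit $3$-space. For a linear limit let $\mathcal Z$ be the Hausdorff limit of the steep points. Away from $\mathcal Z$ the surfaces are two-sheeted coverings, and the convergence is smooth by Allard's theorem. To center Lemma \ref{frequency} at $x_k\in\Sigma_k$ we rotate $L$ by the least angle so that it contains $x_k$.

\begin{proposition}\label{steep}
Let $U$ be a linear limit and $q\in\mathcal Z$. Then both values of $U$ tend in mean to a common value at $q$. Either $U$ is conical about $q$, or $q$ is isolated in $\mathcal Z$ and the topology of $\Sigma_k$ near $q$ stays bounded.
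\end{proposition}
\begin{proof}
\textbf{Step 1:} \emph{There is $c_1>0$ such that $m\le1-c_1$ at steep points whenever $E+\rho^2$ is small.} Otherwise $m\ge1-o(1)$ along a sequence with $E+\rho^2\to0$. As the center is steep, $E$ reaches a fixed small $\eps$ at some smaller radius $r_k$, and above $r_k$ we have $m\ge1-o(1)-CE$. By \eqref{growth}, $E\sin^2\rho\lesssim r_k^2$ on every bounded range of scales above $r_k$, with a constant independent of the range. By \eqref{Green},
\[r_k^{-2}\int_{B_\rho}|\nabla u|^2\lesssim o(1)+E+\tau.\]
The right side is small for suitable large $\rho/r_k$. So the limit at scale $r_k$ consists of two planes parallel to $L$. One passes through the center, and they are distinct since $E=\eps$. The convergence is then smooth, and the center is not steep, a contradiction.

By \eqref{mono}, the integral of $R$ over a fixed range of scales is eventually bounded independently of the range. So \eqref{R} and \eqref{growth} show that $E\sin^2\rho$ decays like a power of $\rho$ in the limit. This is the first assertion.

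\textbf{Step 2:} Center at steep points $x_k\to q$. \emph{Either $U$ is conical about $q$, or $m\ge\kappa>0$ at all small scales of the limit.} On $\R^2$, if $m\to0$ at all scales, then $\int\tau\,ds=o(M_k^2)$ and $U$ is conical. On $\S^2$, if the second alternative fails, \eqref{mono} gives $\limsup_k m\lesssim\rho^2$ for all small $\rho$. Then $E/\mu^2$ grows by a factor $1+O(\rho)$ per dyadic scale, so it stays bounded, and $\limsup_k\delta/\mu^2\lesssim\rho^2$. By \eqref{LiYau}, $\int|x_k^\perp|^2=o(\mu^2)$, and $U$ is conical.

\textbf{Step 3:} \emph{If a linear limit is homogeneous of degree $\alpha\in(0,1)$, then $\alpha=\frac12$ and $\mathcal Z\subset\{0\}$.} The sum of the values vanishes, so the limit is $\pm\rho^\alpha\Gamma(\theta)$. By Step 1, $\Gamma''+\alpha^2\Gamma=0$ where $\Gamma\ne0$. Hence $\Gamma$ is Lipschitz. At a nonzero point of $\mathcal Z$ both alternatives of Step 2 would fail: the limit is not conical there, and $E$ does not grow geometrically. So $\Gamma$ is a smooth two-valued periodic solution, and $\alpha=\frac12$.

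\textbf{Step 4:} Assume the second alternative, and let $r_k$ be the radius where $E$ reaches $\eps(\kappa)$. Take radii $\rho_k'\gg r_k$ which are small compared with the scale of $U$. By \eqref{mono} there are ranges of scales, above and below $\rho_k'$ and of length tending to infinity, on which $E\to0$, $\int R\to0$ and $m$ tends to a constant. By \eqref{R} the corresponding limits are homogeneous of degree $1-m\in(0,1)$. So $m\to\frac12$ on both ranges. By \eqref{mono} the same holds near $\rho_k'$, where again $\int R\to0$. By Step 3 there is no steep point at distance $\rho_k'$ from $x_k$. Thus all steep points near $q$ lie within $Cr_k$ of $x_k$.

The varifold limit at scale $r_k$ contains the origin and is asymptotic to a double plane. It differs from that plane since $E=\eps(\kappa)$. So it is not a cone, the convergence is smooth, and the topology is bounded.
\end{proof}

\begin{proposition}\label{wingsIV}
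Suppose the genus tends to infinity. Then type I does not occur. In type IV, after a rotation of $\R^3$, the limit of $u/\mu$ is $\pm p_+x_3$ for $x_3>0$ and $\pm p_-x_3$ for $x_3<0$, where $|p_+|=|p_-|>0$.
\end{proposition}
\begin{proof}
In type IV the limit $U$ is conical about some $p$, since otherwise Proposition \ref{steep} bounds the genus. The sum of its values is linear, hence zero by the choice of $L$. So $U=\pm\Gamma(\theta)\sin\rho$, with $\Gamma''+\Gamma=0$ where $\Gamma\ne0$. If $\Gamma$ has a zero, \eqref{nonzero} shows that $U$ has the stated form with $p_\pm\ne0$. Otherwise $U$ is $\pm$ a linear map of rank two. We exclude this case together with type I. Put $\varphi=\mu$ in the former and $\varphi=1$ in the latter.

It suffices to bound the topology near $p$. Choose $x_k\to p$ steep in type IV, and of maximal curvature near $p$ in type I. If there is no such sequence, there is nothing to prove. Choose two great spheres through $x_k$ that approximate the two sheets away from $\pm p$ to order $o(\varphi)$. Let $\rho_k\to0$ be the least radius such that, at all scales from $\rho_k$ to a small fixed $\rho_0$, the surface consists of two graphs over them with scale invariant $C^1$ norm at most $\eps_1\varphi$. Here $\eps_1$ is small and fixed.

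For either graph let $a_j$ be the scale invariant $L^2$ distance, on the $j$-th of a family of overlapping dyadic annuli, to the nearest great sphere through $x_k$. Apart from linear functions, the Fourier modes of a harmonic function on an annulus have growth exponents at distance at least one from $1$. By compactness, $a_j\le\frac12\max_{|i-j|\le l}a_i$ for some fixed $l$, as in \cite{AA}. So $\sum a_j$, and with it the total rotation of the nearest spheres, is bounded by the values of $a_j$ at the two ends.

Blow up at scale $\rho_k$, taking the linear limit in type IV. If the result is conical about the origin, it is a pair of transverse planes. Then $\sum a_j=o(\varphi)$, contradicting the choice of $\rho_k$. Suppose it is conical about another point. In type IV its values agree only at the vertex, which is impossible as $0\in\mathcal Z$. In type I the origin is a regular point, so the rescaled curvature is bounded, and so is the topology. If the result is not conical, the topology is bounded by Proposition \ref{steep} or by smooth convergence.

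It remains to show $|p_+|=|p_-|$. The Jacobian $j$ of $X/|X|$ satisfies $j\le1+O(|u|^2)$ and $\int j=8\pi>|\Sigma|$. Hence
\begin{equation}\label{jac}
\int|1-j|\lesssim\mu^2.
\end{equation}
Away from the equator $j=1-\frac12|\nabla u|^2+|u|^2+o(\mu^2)$. Insert this in $\int jx_3/|X|=0$, and use $\int x_3=0$ and $\int x_3|\nabla u|^2=\int x_3|u|^2$. We obtain $\int x_3|u|^2=o(\mu^2)$, as required.
\end{proof}

\section{The coordinate functions in the limit}\label{sec:coord}

From now on the $\Sigma_k$ are linearly full in $\S^n$, $n\ge4$, and their genus tends to infinity. Orthonormal bases of $\cL_k$ converge by Lemma \ref{compact} to a basis of a space $\cL_\infty$ of dimension $n+1$.

In types II and IV the limit consists of four hemispheres, the \emph{wings}, on which the convergence is smooth. Let $z=(x_1,x_2)$ be coordinates in the plane of their boundary circle, and $h=\sqrt{1-|z|^2}$. Let $\eps_i$ be the sign of $dx_1\wedge dx_2$ on the $i$-th wing. As the limit is a cycle, we may assume $\eps=(1,1,-1,-1)$. Put $\nu_i=\eps_in_i$. In type IV all $\nu_i$ equal $e_3$, and $u/\mu\to p_ix_3$ with $p_1=-p_2=p_+$ and $p_3=-p_4=p_-$.

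The limit is \emph{reducible} if, after relabelling, $\nu_1=\nu_3$ in type II or $p_1=p_3$ in type IV. Wings $1,3$ then form an oriented sphere, and so do wings $2,4$. Type III is always called reducible. When its sheets are cut along a great circle we number the halves in the same way, so that $\nu_1=\nu_3=-\nu_2=-\nu_4$.

\begin{lemma}\label{space}
One of the following holds.
\begin{enumerate}
\item[(a)] The limit is reducible, and all functions in $\cL_\infty$ are linear on each of its two spheres.
\item[(b)] We have $n=4$, and $\cL_\infty$ is spanned by $x_1,x_2$ and the functions equal to $\sigma_ih$ on the $i$-th wing, where $\sum\sigma_i=0$. In type III the wings are obtained by cutting along a suitable great circle.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider types II and IV, and let $f\in\cL_k$ converge to $f_i$ on the wings. Suppose $g\in\cL_k$ converges to $\sigma_ih$. Since $\int|\nabla g|^2=2\int g^2$ holds for $g$ and for its limit, no energy of $g$ concentrates on the circle. Test the equation for $g$ with $\zeta\chi(f)$, where $\zeta$ and $\chi$ are smooth. In the limit,
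\begin{equation}\label{match}
\sum_i\sigma_i\chi(f_i)=0\quad\text{on the circle}.
\end{equation}
The identities $\int d(\zeta\chi(f))\wedge dx_j=0$ give \eqref{match} for $\sigma=\eps$ as well. Testing the equation for $f$ with functions of $z$ shows that $\sum f_i$ satisfies the Neumann condition, so it is linear in $z$.

If the limit is not reducible, $\eps$ and the slopes of the coordinates (and of $u/\mu$ in type IV) span all $\sigma$ with zero sum. So the $f_i$ have a common boundary value, linear in $z$. As $\dim\cL_\infty\ge5$, we obtain (b).

If the limit is reducible, \eqref{match} shows that the $f_i$ join to $H^1$ functions $f^1,f^2$ on the two spheres. In type III this is part of Lemma \ref{compact}. Three ambient linear functions identify each sphere isometrically with $\S^2$. Testing with functions of these shows that $f^1+f^2$ is linear. Subtracting a linear function, we consider the space $\mathcal W$ of those $f^1$ for which $f^2=-f^1$. It has dimension at least two.

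As $\max(f,0)$ is a subsolution of $\Delta+2$, so is $|f^1|$. Testing with the positive and negative parts of $f^1$ gives $\int|\nabla f^1_\pm|^2\le2\int(f^1_\pm)^2$. If $f^1$ changes sign, a combination of $f_+^1$ and $f_-^1$ has mean zero, and is therefore a linear function $\ell$. So $f^1$ lies in the span of $\ell$ and $|\ell|$. The sign-changing elements form a nonempty open subset of $\mathcal W$, and creases along different circles cannot cancel in a sum. Hence $\mathcal W$ consists of linear functions, or is spanned by $\ell$ and $|\ell|$ for a single $\ell$. In types II and IV, $\mathcal W$ contains the linear function vanishing on the circle, which determines $\ell$. These are cases (a) and (b).
\end{proof}

\section{Pairs of oriented spheres}\label{sec:pair}

\begin{proposition}\label{nopair}
Case (a) of Lemma \ref{space} does not occur.
\end{proposition}
\begin{proof}
Here $n=4$ or $n=5$. A \emph{reference} is a pair of oriented $3$-spaces spanning $\R^{n+1}$. For $n=4$ choose positive orthonormal bases of both with the same first vector. They define coordinates $t\in\R$ and $Z_1,Z_2\in\R^2$, and
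\[|x|^2=t^2+|Z_1|^2+|Z_2|^2+2Z_1\cdot\Gamma Z_2\]
for a matrix $\Gamma$. For $n=5$ we omit $t$ and have $Z_1,Z_2\in\R^3$.

Identify $\cL_k$ with $\cL_\infty$ by convergent bases. By (a) there are references for which $Z_2$ tends to zero on the first sphere and $Z_1$ on the second. Since $|x|=1$, the map $(t,Z_j)$ then tends to an orientation preserving isometry from the $j$-th sphere to $\S^2$. Among nearby references choose one minimizing
\[H=\big\|\,|Z_1||Z_2|\,\big\|>0.\]
For a rotation $P$ put
\[X_P=(t,Z_1+PZ_2),\qquad q_P=|X_P|^2-1,\qquad\eta_P=dX_P-X_P\times*dX_P.\]
With $T=\min(|\nabla Z_1|,|\nabla Z_2|)$ set
\[D^2=H^2+\|T\|^2+\sup_P\|\eta_P\|^2.\]
Then $D\to0$, because the coordinates lose no energy in the limit. We show that all three terms are $o(D^2)$.

As $x$ is an isometric immersion, $\max(|\nabla Z_1|,|\nabla Z_2|)\approx1+T$, and
\begin{equation}\label{algebra}
\begin{gathered}
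q_P=2Z_1\cdot(P-\Gamma)Z_2,\qquad\big||dX_P|^2-2\big|\lesssim|P-\Gamma|\,(T+T^2),\\
2\,\partial Z_1\cdot(P-\Gamma)\,\partial Z_2=\partial X_P\cdot\partial X_P=\eta_P^{1,0}\cdot\partial X_P.
\end{gathered}
\end{equation}
The equation for the product $Z_1\otimes Z_2$ gives $\|Z_1\otimes Z_2\|_{H^1}\lesssim D$.

\textbf{Step 1:} \emph{$H=o(D)$.} Let $\chi$ be a function of $|Z_2|/|Z_1|$, equal to $1$ on $[0,\frac18]$ and to $0$ beyond $\frac14$. Work away from the points $t=\pm1$. Where $\chi$ varies, the area and the energy of the $Z_j$ are $O(D^2)$. Where $\chi\neq0$, either $|\nabla Z_2|=T$ or $1\lesssim|\nabla Z_2|\lesssim|\nabla(Z_1\otimes Z_2)|$, and the latter set has area $O(D^2)$. So $\chi Z_2/D$ is locally bounded in $H^1$. Its limit $v_1$ on the first sphere solves $\Delta v_1=-2v_1$ and has energy at most one. The points $t=\pm1$ are therefore removable, and $v_1$ is linear. Define $v_2$ likewise.

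The zero sets of $Z_2-Dv_1(t,Z_1)$ and $Z_1-Dv_2(t,Z_2)$ form a new reference. Since $Z_1\otimes Z_2/D$ converges in $L^2$, the new value of $H$ is $o(D)$. The claim follows by minimality.

\textbf{Step 2:} \emph{$\sup_P\|\eta_P\|=o(D)$.} Drop the index $P$. Let $N$ be the cross product of the derivatives of $X$ along a positive orthonormal frame, and let $V=\frac13\int X\cdot N$ be the enclosed volume. Pointwise,
\begin{equation}\label{etapoint}
|\eta|^2=(1+|X|^2)|dX|^2-\tfrac14|dq|^2-4X\cdot N.
\end{equation}
Integrating and using $\Delta X=-2X$, we get
\begin{equation}\label{degree}
\int|\eta|^2+\tfrac34|dq|^2=4(|\Sigma|-8\pi)+2\int q^2-12\Big(V-\frac{8\pi}3-\frac12\int q\Big).
\end{equation}
The first term on the right is negative. To estimate the last, fix a small $\vartheta>0$ and let $\omega\colon\R^3\to\mathbb Z$ be the winding number of $X$, so that $V=\int_{\R^3}\omega$. In the region $|q|>\vartheta/4$ the map $X$ has area at most $C_\vartheta D^2$. By the relative isoperimetric inequality, $\omega$ differs there from twice the characteristic function of the unit ball by at most $C_\vartheta D^3$ in $L^1$.

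Choose a radial function $F$ with $|F|\lesssim|q|$, equal to $(|X|^3-1)/3$ for $|q|\le\vartheta/2$ and to zero for $|q|\ge\vartheta$. Stokes' theorem gives
\[V-\frac{8\pi}3=\int F\,\frac{X\cdot N}{|X|^3}+O(C_\vartheta D^3).\]
By \eqref{algebra} and \eqref{etapoint}, $|X\cdot N-1|\lesssim|q|+T+T^2+|dq|^2+|\eta|^2$. So the last bracket in \eqref{degree} is $O(HD+\vartheta D^2+C_\vartheta H^2+C_\vartheta D^3)$. As $\vartheta$ is arbitrary, the claim follows.

\textbf{Step 3:} \emph{$\|T\|=o(D)$.} Subtracting the last identity in \eqref{algebra} for different $P$ shows that
\begin{equation}\label{rot}
|\partial Z_1\cdot P\,\partial Z_2|\lesssim(1+T)\sup_{P'}|\eta_{P'}|\quad\text{for every rotation }P.
\end{equation}
The supremum is $o(D)$ in $L^2$, since $\eta_P$ is affine in $P$. For $n=5$ the rotations span all matrices, and we are done.

For $n=4$ write $\Gamma=\lambda P_0+\Gamma^-$, with $\lambda\ge0$, a rotation $P_0$ and an anticonformal $\Gamma^-$. If $a,b\in\mathbb C^2$ satisfy $a\cdot Pb=0$ for all rotations and for one reflection $P$, then $a=0$ or $b=0$. In types II and III the two oriented spheres are distinct, so $|\Gamma^-|\approx1$. Then \eqref{algebra} and \eqref{rot} give $T\lesssim\sup_P|\eta_P|$.

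In type IV the principal angles of the reference are $0$, $o(\mu)$ and one angle comparable to $\mu$. Hence $|\Gamma^-|\approx|P_0-\Gamma|\approx\mu^2$, and the same argument gives
\[T\lesssim\sup_P|\eta_P|+\mu^{-2}|\eta_{P_0}|.\]
Repeat Step 2 for $P_0$. Now $|q|\lesssim\mu^2|Z_1||Z_2|$ is uniformly small, so no cutoff is needed. Keeping the factor $|P_0-\Gamma|$ in \eqref{algebra} and absorbing $|dq|^2+|\eta|^2$, we obtain
\[\|\eta_{P_0}\|^2\lesssim\mu^4\Big(H^2+HD+\int|Z_1||Z_2|\,T^2\Big).\]
Where $|Z_1||Z_2|>\vartheta$, we have $|q_P|\gtrsim\vartheta$ on an arc of rotations of definite length. The definition of $\eta_P$ implies $|q_P||dX_P|\lesssim|\eta_P|$, so $T\lesssim\vartheta^{-1}\sup_P|\eta_P|$ there. Thus the last integral is $o(D^2)$, and $\|T\|=o(D)$.
\end{proof}

\section{Four hemispheres}\label{sec:four}

\subsection{Two identities}
An \emph{axis} is an orthonormal pair $e_1,e_2$. Write $x=(z,y)$ with $z=x_1+ix_2=re^{i\theta}$ and $h=|y|$. Let $b$ be the matrix $(e_i^\perp\cdot e_j^\perp)_{i,j\le2}$, with polar components $b_{rr},b_{\theta\theta}$. For $\psi\in\cL$ put
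\begin{gather*}
\alpha=x_1dx_2-x_2dx_1,\qquad J\,dA=dx_1\wedge dx_2,\qquad\eta=d\psi-*\alpha,\\
\Omega=y\,d\psi-\psi\,dy,\qquad\Xi=y\,dh-h\,dy.
\end{gather*}
From $\nabla x_i\cdot\nabla x_j=\delta_{ij}-x_ix_j-b_{ij}$ we get $b_{rr}\le h^2$ and
\begin{equation}\label{gram}
\begin{gathered}
|\alpha|^2=r^2(1-b_{\theta\theta}),\qquad|dy|^2=r^2+\tr b,\\
|\Xi|^2=|y\wedge dy|^2=b_{rr}+h^2b_{\theta\theta}=h^2-J^2+\det b.
\end{gathered}
\end{equation}

\begin{lemma}\label{identities}
We have
\begin{equation}\label{main}
\int|\eta|^2+(3r^2-1)b_{\theta\theta}+2\det b=\int2(\psi-J)^2+b_{rr}.
\end{equation}
Let $D^2=\int\tr b+(\psi-J)^2$ and assume $|\psi|\lesssim1$. Then $\|\eta\|\lesssim D$, and for all $t>0$
\begin{equation}\label{noncon}
\int_{|\psi|<t}|\Omega|^2\lesssim tD^2,\qquad\int_{h<t}|\Xi|^2\lesssim tD^2.
\end{equation}
If $|\psi|\lesssim t$ on $\{h<t\}$, then also $\int_{h<t}(\psi-J)^2\lesssim tD^2$.
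\end{lemma}
\begin{proof}
By Stokes' theorem $\int\langle df,*\alpha\rangle=2\int fJ$ for every function $f$. Hence
\[\int|\eta|^2=2\int(\psi-J)^2+\int|\alpha|^2-2J^2.\]
Now \eqref{main} follows from \eqref{gram} and from $\int(2-3r^2)=\int\tr b$, which restates $\int|dz|^2=2\int r^2$.

Let $\gamma(\psi)$ be $\psi/t$ truncated at $\pm1$, and $G=\psi^2\gamma$. Integration by parts gives
\begin{align*}
\int\gamma'|\Omega|^2&=\int G'|dy|^2-2\psi\gamma h^2,\\
\int G'|\alpha|^2&=\int G'|\eta|^2+4GJ-2G\psi.
\end{align*}
Therefore
\[\int\gamma'|\Omega|^2=\int G'\big(|\eta|^2+\tr b+r^2b_{\theta\theta}\big)-2\int\psi\gamma\big((\psi-J)^2+h^2-J^2\big).\]
Since $0\le G'\le3|\psi|$ and $J^2\le h^2$, the first bound in \eqref{noncon} follows.

For the others we may assume $t\le\frac14$. Let $\xi$ be the vector field dual to $*\alpha$, and $\dot y=dy(\xi)$. Then
\[\Omega(\xi)=(|\alpha|^2+\eta(\xi))\,y-\psi\dot y,\qquad y\cdot\dot y=r^2J,\qquad|\dot y|^2=|\alpha|^2-r^2J^2,\]
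and $|y\wedge\dot y|^2=r^2(b_{rr}-\det b)$. Where $b_{\theta\theta}+|\eta|\le\frac14$, take the inner and the wedge product of $\Omega(\xi)$ with $\dot y$. This gives, for $h\le\frac14$,
\[(\psi-J)^2\lesssim|\Omega|^2+(\psi^2+h^2)(|\eta|^2+\tr b),\qquad b_{rr}\lesssim|\Omega|^2+h^2(|\eta|^2+\tr b).\]
Both are trivial at the remaining points. They prove the last assertion, and the bound for $\Xi$ on $\{|\psi|\le8t\}$. On $\{h<t,\ |\psi|>8t\}$ either $|\eta|\ge1$ or $|\Omega|\ge|\psi|/2$. So $b_{rr}\lesssim t^2(|\eta|^2+|\Omega|^2/\psi^2)$ there, and we sum over dyadic values of $|\psi|$.
\end{proof}

\subsection{The wings}
For the rest of this section assume case (b) of Lemma \ref{space}. Put $\varphi=\mu$ in type IV and $\varphi=1$ otherwise. For each axis near the limit axis let $\psi$ be the $L^2$ projection of $J$ to $\cL$. Let $D_*>0$ be the infimum of $D$ over these axes. A sequence of axes is \emph{admissible} if $D\lesssim D_*$.

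For the limit axis $J\to\eps_ih$, and this function belongs to $\cL_\infty$. This is where the fifth coordinate is used. It follows that
\[D_*=o(\varphi).\]
Indeed, in type IV we have $\int\tr b=o(\mu^2)$, as the energy of $u/\mu$ does not concentrate. Also $|J-x_3|\lesssim|x_3|(|1-j|+|u|^2)+|u||\nabla u|$, so $\|J-x_3\|=o(\mu)$ by \eqref{jac}. Conversely, $D=o(\varphi)$ forces the plane of the axis to converge to that of the circle. Thus $\psi\to\eps_ih$ for admissible axes, and for fixed $t$ and large $k$ the mean value inequality gives $|\psi|\lesssim t$ on $\{h<t\}$.

In type III small necks might join the wings. Call this type \emph{rough} if $D_*/\mu\to\infty$. In the rough case we admit only axes in $L$, so that $\int\tr b\lesssim\mu^2=o(D^2)$. This loses nothing: an axis makes an angle $O(D+\mu)$ with $L$, so projecting it changes $D$ by a bounded factor.

\begin{lemma}\label{wings}
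For admissible axes there are unit vectors $n_i^k\to n_i$ and linear maps $A_i\colon\R^2\to n_i^\perp$, $\gamma_i\colon\R^2\to\R$, not all zero, with $\sum\gamma_i=0$ and
\[y=n_i^kh+DA_iz+o(D),\qquad\psi=\eps_ih+D\gamma_iz+o(D)\]
on compact subsets of the $i$-th open wing. The expansions hold in $C^\infty$, except in the rough case. There $A_i=0$, and they hold in $L^2$, with weak convergence of the derivatives.
\end{lemma}
\begin{proof}
\textbf{Step 1:} \emph{Convergence on the wings.} Work on $\{h>t\}$, with constants depending on $t$. There $|J|=h+O(|b|)$, $(\Delta+2)h=|\Xi|^2/h^3$, and $|\psi|-h$ is $O(D)$ in $H^1$. So the set where $\big||\psi|/h-1\big|>\frac18$ has area $O(D^4)$ and carries energy $O(D^2)$ of $\psi$.

Consider type III with $D\lesssim\mu$. By (b) and \eqref{nonzero}, over either open half of $\S^2$ there is a vector $a\ne0$ with $u/\mu-a\psi\to0$, locally uniformly. If $|\psi|\le h/2$ at some point, then $|\psi|\le3h/4$ on the ball of radius $\mu^{3/2}$ about it, because $u/\mu$ is almost constant there. This ball has area $\gtrsim\mu^3\gg D^4$, a contradiction. So the sign of $\psi$ separates the sheets, and they converge smoothly by Allard's theorem.

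Thus, outside the rough case, the wings are smooth graphs over the $z$-disc. The Poincar\'e inequality for $y/h$ and elliptic estimates give
\[y=n_i^kh+Dv_i+o(D),\qquad\psi=\eps_ih+Dg_i+o(D),\]
where $v_i\perp n_i$ and $(\Delta+2)v_i=(\Delta+2)g_i=0$ on the open hemisphere.

In the rough case $v_i=0$. Take $K(s)=s-1$ for $s\ge\frac12$ and $K(s)=0$ for $s\le0$. The functions $hK(\pm\psi/h)$ are $O(D)$ in $H^1$, and $\Delta+2$ maps them to $O(D^2)$ in $L^1$. Lemma \ref{compact} gives the limits $g_i$, provided the set where $\psi$ and $J$ have opposite signs has area $o(D^2)$. To see this, let $\chi$ be a cutoff which is $1$ for $s\ge\frac12$ and $0$ for $s\le0$, and project $\chi(\psi/h)$ to $\S^2$ with orientations. The result has total variation $O(D^2)$, so it is within $\frac12$ of its limit $\pm1$ off a set of area $O(D^4)$. Off further sets of area $O(\mu^2)$ the projection is two-to-one. Hence $\psi$ and $J$ have the same sign off a set of area $O(D^4+\mu^2)=o(D^2)$.

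\textbf{Step 2:} \emph{The limits are linear.} Divide \eqref{main} by $D^2$. On $\{h<t\}$ the right side is $O(t)$ by Lemma \ref{identities}, and the left side controls $b_{\theta\theta}$. Letting $k\to\infty$ and then $t\to0$ gives
\begin{multline}\label{limitid}
\sum_i\int\Big(|\nabla g_i|^2-2g_i^2+\frac{3r^2-1}{r^2}|\partial_\theta v_i|^2-r^2|v_i-h\partial_hv_i|^2\Big)dh\,d\theta\\
+\lim_{t\to0}\limsup_{k\to\infty}D^{-2}\int_{h<t}b_{\theta\theta}\le0.
\end{multline}
Each term is integrable, as $\eta$, $\psi-J$ and $\sqrt{\tr b}$ are $O(D)$ in $L^2$. The Fourier modes of $g_i$ and $v_i$ are multiples of $f_le^{\pm il\theta}$, where
\[f_l=(l+h)E_l,\qquad E_l=\Big(\frac{1-h}{1+h}\Big)^{l/2},\qquad l\ge0.\]
For such a mode the $h$-integral of the two $g$-terms is $-f_l(0)f_l'(0)=l(l^2-1)$. The two $v$-terms equal
\[\frac{l^2E_l^2}{1-h^2}\big((2-3h^2)(l+h)^2-(1+lh)^2\big)=\frac{d}{dh}\Big(lE_l^2\,(lh^3+2l^2h^2+lh+1-l^2)\Big),\]
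and so also integrate to $l(l^2-1)$. Hence all modes with $l\ge2$ vanish, and so does the last term of \eqref{limitid}. No part of $D^2$ is therefore lost near the circle.

The mode $f_0=h$ of $v_i$ is absorbed in $n_i^k$. The function $\psi-J$ is orthogonal to $\cL$, and to the constants since $\int J=0$. By (b) the zero modes of the $g_i$ vanish, and their first modes sum to zero. Since the wings carry all of $D^2$, the first modes are not all zero.
\end{proof}

We record three linear relations. For a linear function $\ell$ of $z$, the integral of $\langle\ell\,dh-h\,d\ell,dx_j\rangle$ over a hemisphere is $-\pi\partial_j\ell$. We have $\int\langle\Omega,dx_j\rangle=0$ and $\int\langle y\wedge dy,dx_j\rangle=0$, as Wronskians are coclosed, and $\int\eta\wedge dx_j=0$, as $\eta$ is closed. By Lemma \ref{identities} the set $\{h<t\}$ contributes $O(\sqrt tD)$ to each integral. Therefore
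\begin{equation}\label{relations}
\sum(n_i\gamma_i-\eps_iA_i)=0,\qquad\sum n_i\wedge A_i=0,\qquad\sum\eps_i\gamma_i=0.
\end{equation}

\subsection{The common axis}
By Lemma \ref{wings} each wing is, to first order, a tilted hemisphere. We show that the four tilts come from one tilt of the axis. In types II and III let $\cA\subset(\R^3)^4$ consist of the quadruples $(a-(a\cdot n_i)n_i)_i$ with $a\in\R^3$. In type IV let it consist of the quadruples $(a-\lambda p_i)_i$ with $a\perp e_3$ and $\lambda\in\R$.

\begin{lemma}\label{common}
For $j=1,2$ the quadruple $o=(A_ie_j)_i$ lies in $\cA$.
\end{lemma}
\begin{proof}
We may assume that we are not in the rough case. For a reducible limit, call a vector $e$ \emph{thin} if it is orthogonal to all $n_i$, and in type IV also to all $p_i$. Then $o\in\cA$ if and only if
\begin{equation}\label{twoconditions}
o_1=o_3,\quad o_2=o_4,\qquad\text{and}\qquad e\cdot o_1=e\cdot o_2\ \text{ for all thin }e.
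\end{equation}
Let $\cA'$ be defined by the first two equations for a reducible limit, and let $\cA'=\cA$ otherwise.

\textbf{Step 1:} \emph{$o\in\cA'$.} In type III this follows from the first two relations in \eqref{relations}. Consider types II and IV. Fix $\vartheta>0$, then $\vartheta'\ll\vartheta$, then a large $\Lambda$, and put $\varrho=\Lambda D/\varphi\to0$. Let $\chi_i$ be a cutoff function of $(y/h-n_i^k)/\varphi$, equal to $1$ near the origin and with small fixed support. Let $\chi_i'$ be a similar one supported in the ball of radius $\vartheta'$. Let $G_t(h)$ rise linearly from $0$ to $1$ on $[t,2t]$. With $\zeta=x_j/r$ put
\[O_i(t)=\int\zeta\chi_i\langle\Xi,dG_t\rangle.\]
For fixed small $t$, $O_i(t)/D\to\pi o_i+O(t)$. Since $d(y/h)=-\Xi/h^2$ and $\dv\Xi=y|\Xi|^2/h^3$, we have $|\dv(\chi_i\Xi)|\lesssim|\Xi|^2/(\varphi h^2)$. So \eqref{noncon} gives
\begin{equation}\label{transport}
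|O_i(t)-O_i(\varrho)|\lesssim D/\Lambda+tD.
\end{equation}
Let $c_i(\theta)$ be the oriented integral of $\chi_i'\,dG_\varrho$ over a level set of $\theta$, with the sign chosen so that the corresponding integral of $\chi_i'\,dG_t$ is one. By Stokes' theorem and \eqref{noncon},
\[\int|c_i-1|\,d\theta\lesssim\int_{\varrho<h<2t}|\nabla\chi_i'|\lesssim\frac1{\vartheta'\Lambda}.\]

Divide the circle into equal arcs $I$ of length about $\varrho$. Call $I$ \emph{good} if the mean of each $|c_i-1|$ over $I$ is at most $\vartheta'$, and if for all $l\ge1$ the integral of $\tr b$ over the part of $\{h<\frac14\}$ above the dilated arc $lI$ is at most $l\varrho^{1/2}D^2$. By the maximal inequality, the proportion of other arcs is $O(1/(\vartheta'^2\Lambda))+o(1)$. Put
\[T_I=\Big(\frac1\varrho\int_{\theta\in I}\chi_i\langle\Xi,dG_\varrho\rangle\Big)_i,\qquad\text{so that}\quad\sum_I\varrho\,|T_I|^2\lesssim D^2\]
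by \eqref{noncon}. We claim that, uniformly over good arcs,
\begin{equation}\label{local}
\dist(T_I,\cA')\le\vartheta|T_I|+o(D).
\end{equation}
Granting this, sum over $I$, use the Cauchy--Schwarz inequality on the other arcs, and apply \eqref{transport}. Letting $k\to\infty$, $\Lambda\to\infty$, $t\to0$ and $\vartheta\to0$ gives $o\in\cA'$.

To prove \eqref{local}, take any sequence of good arcs and rescale by $1/\varrho$ about their midpoints. On bounded sets $\tr b$ is $o(\varphi^2)$ in mean. So the limit is invariant under translation along the axis.

In type II its cross-section is a cone or a union of lines, with at most four ends. By the condition on $c_i$ there are exactly four ends, and the $i$-th is within $O(\vartheta')$ of the ray $\R_+n_i$ on the shell $1<h<2$. Two disjoint lines can occur only for a reducible limit, since the two halves of an oriented plane have opposite signs $\eps_i$.

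In type IV the varifold limit is a double plane. So the scale is flat for the $3$-space spanned by the axis and $e_3$, and we take the linear limit. It is a continuous function of one variable, the sum of its values is affine, and by Proposition \ref{steep} each value is affine where the two differ. If they agree on an interval they agree everywhere, by the bound on $M(s+l)$ in Lemma \ref{frequency} applied to the plane they define. So the graph again consists of two lines, or of four rays from one point. The condition on $c_i$ implies $M\gtrsim\varphi$. It also implies $M\lesssim\varphi$, since otherwise the limit would vanish on an interval, and hence everywhere. Normalizing by $\varphi$, the four ends have slopes within $O(\vartheta')$ of the $p_i$, and two lines can occur only for a reducible limit.

In both types the offsets of the four ends from the origin form a quadruple $o'$ with $|o'|=O(\vartheta')$ and $\dist(o',\cA')\lesssim\vartheta'|o'|$. Moreover $T_I/(\varphi\varrho)\to o'+O(|o'|^2)$. This proves \eqref{local}.

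\textbf{Step 2:} \emph{The last condition in \eqref{twoconditions}.} Let the limit be reducible and $e$ thin. There is a bounded vector $a'$ such that $\psi'=a'\cdot y/\varphi$ converges to $\eps_ih$ on wings $1,3$ and to $-\eps_ih$ on wings $2,4$. The Wronskian $\omega=\psi\,d\psi'-\psi'd\psi$ satisfies $|\omega|\lesssim|\Omega|/\varphi$.

Since $\|e\cdot y\|=o(\varphi)$, we can subtract $o(\varphi)$ multiples of $\psi$ and $\psi'$ from $e\cdot y$ to obtain $f\in\cL$ orthogonal to both. On the wings
\[f=\sigma_i^kh+D\,e\cdot A_iz+o(D),\qquad\kappa:=\max_i|\sigma_i^k|=o(\varphi).\]
If $\kappa\lesssim D$, then $f/D$ converges to an element of $\cL_\infty$, and the $e\cdot A_i$ are equal by (b). So suppose that $\lambda=D/\kappa\to0$, and note that $D'=D/\varphi=o(\lambda)$. Then $F=f/\kappa$ converges to $\sigma_ih$ with $\sigma=\pm(1,-1,1,-1)$.

We compare $F$ with $\Theta=K\psi$. Here $K$ is a smooth $0$-homogeneous function of $(\psi,\psi')$, supported in $|\psi'|\le2|\psi|$ and equal to $\eps_i\sigma_i^k/\kappa$ near the ray of the $i$-th wing. We have $|\psi\,dK|\lesssim|\omega|/|\psi|\lesssim|d\psi|+|d\psi'|$ on this sector. Using \eqref{flux} for $|\psi|<D'$ and \eqref{noncon} for $|\psi|>D'$, we get
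\begin{equation}\label{angular}
\int_{|\psi'|\le2|\psi|}|\omega|^2/\psi^2\lesssim D'.
\end{equation}
Put $Q_\zeta(v)=\int\zeta|\nabla v|^2-(2\zeta+\frac12\Delta\zeta)v^2$. As $\Theta$ is a $1$-homogeneous function of eigenfunctions, integration by parts bounds $|Q_\zeta(\Theta)|$ by $\sup|\zeta|$ times \eqref{angular}, up to a constant. As $F\in\cL$, the difference $v=F-\Theta$ satisfies
\[Q_\zeta(v)=Q_\zeta(\Theta)+\int\langle\Theta\,dF-F\,d\Theta,d\zeta\rangle.\]
Take $\zeta=1$. On the wings $v=O(\lambda)$, and the Sobolev inequality absorbs the $L^2$ norm of $v$ on a thin fixed neighbourhood of the circle. Hence $\|v\|_{H^1}^2\lesssim D'+\lambda^2=o(\lambda)$. Taking $\zeta=x_j$ now gives
\[\int\langle\Theta\,dF-F\,d\Theta,dx_j\rangle=o(\lambda).\]
Here $\Theta\,dF-F\,d\Theta=K(\psi\,dF-F\,d\psi)-(\Theta+v)\psi\,dK$. The last term has $L^1$ norm $O(D'+\|v\|\sqrt{D'})=o(\lambda)$. The first is bounded by $C|\Omega|/\kappa$, so $\{h<t\}$ contributes $O(t\lambda)$. Evaluating on the wings as for \eqref{relations}, we obtain $\sum\sigma_i\,e\cdot o_i=0$. With Step 1 this gives $e\cdot o_1=e\cdot o_2$.
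\end{proof}

\begin{proposition}\label{nofour}
Case (b) of Lemma \ref{space} does not occur.
\end{proposition}
\begin{proof}
Take admissible axes. By Lemma \ref{common} there are vectors $a_1,a_2$ whose projections orthogonal to $n_i^k$ tend to $A_ie_1$ and $A_ie_2$. They are bounded, apart from an $e_3$-component of size $O(1/\varphi)$ in type IV. Replace $e_j$ by $e_j+Da_j$ and orthonormalize. The new axes are admissible. In type IV this uses that $e_3^\perp$ is $O(\mu)$ in $L^2$, and that by \eqref{jac} the Jacobians of pairs of components of $X$ differ from linear functions by $O(\mu)$ in $L^2$. On the wings the new $e_j^\perp$ are $o(D)$. So we may assume that all $A_i$ vanish.

Suppose first that $\nu_1+\nu_2\ne0$. We need the balancing condition
\begin{equation}\label{balance}
\sum n_i^k=O(D).
\end{equation}
To see it, test the equation for $y$ with $\zeta=\chi(h)/r^2$, where $\chi=1$ for $h\le\frac14$ and $\chi=0$ for $h\ge\frac12$. For $h\le\frac14$, since $|\nabla h|^2=r^2(1-b_{rr}/h^2)$, the integrand $\langle dy,d\zeta\rangle-2y\zeta$ is $O(|\Xi|)$. The rest of the integral is $-2\pi\sum n_i^k+O(D)$.

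Let $c=\frac12(n_1^k+n_2^k)$. By \eqref{balance}, $c\cdot n_i^k=\eps_i|c|^2+O(D)$ for all $i$. So $(\psi-c\cdot y/|c|^2)/D$ converges to an element of $\cL_\infty$ whose first Fourier mode on the $i$-th wing is $\gamma_iz$. By (b) the $\gamma_i$ are equal. They sum to zero, so they vanish, contradicting Lemma \ref{wings}.

Suppose now that $\nu_1+\nu_2=0$. By \eqref{relations}, $\sum n_i\gamma_i=0$ and $\sum\eps_i\gamma_i=0$. In type II, where $n_1=-n_2$ and $n_3=-n_4$ are independent, this and $\sum\gamma_i=0$ give $\gamma_i=0$. In type III we get $\gamma_1=\gamma_3=-\gamma_2=-\gamma_4$. Tilt the axis once more, with $a_1,a_2$ parallel to $\nu_1$. This keeps $A_i=0$ and changes $J$ on the $i$-th wing by $-D\sum_j(\nu_i\cdot a_j)x_j+o(D)$. So a suitable tilt removes all $\gamma_i$, and again Lemma \ref{wings} is contradicted.
\end{proof}

\section{Reduction of the codimension}\label{sec:main}

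\begin{theorem}\label{reduction}
There is $g_0\in\mathbb N$ with the following property. For every $n\ge3$, a closed connected orientable minimal surface in $\S^n$ of genus at least $g_0$ and area less than $8\pi$ is contained in a great $3$-sphere.
\end{theorem}
\begin{proof}
Otherwise there are such surfaces $\Sigma_k$, linearly full in $\S^{n_k}$ with $n_k\ge4$, whose genus tends to infinity. Since $\dim\cL$ is bounded, we may assume that $n_k$ is constant. By Lemma \ref{types} and Proposition \ref{wingsIV}, a subsequence has a limit to which Lemma \ref{space} applies. Its two cases are excluded by Propositions \ref{nopair} and \ref{nofour}.
\end{proof}

\begin{theorem}\label{least}
There is $g_1\in\mathbb N$ such that for all $g\ge g_1$ and all $n\ge3$, every closed connected orientable, possibly branched, minimal surface $\Sigma\subset\S^n$ of genus $g$ satisfies
\[\Area(\Sigma)\ge\Area(\xi_{1,g}).\]
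Equality holds only if $\Sigma$ is congruent to $\xi_{1,g}\subset\S^3\subset\S^n$.
\end{theorem}
\begin{proof}
Suppose $\Area(\Sigma)\le\Area(\xi_{1,g})$. This is less than $8\pi$ by \cite{Kusner}, so $\Sigma$ is embedded, and it lies in a great $3$-sphere by Theorem \ref{reduction}. Its area is its Willmore energy. By \cite[Theorem 1.1]{HH2}, for large $g$ the surface $\xi_{1,g}$ is, up to M\"obius transformations, the unique minimizer of the Willmore energy among closed immersed surfaces of genus $g$ in $\S^3$. So $\Sigma$ is a M\"obius image of $\xi_{1,g}$. If the transformation is not an isometry, the mean curvature of the image is a nowhere vanishing multiple of $a^\perp$ for some $a\ne0$. This vanishes identically only on a great sphere. Hence $\Sigma$ is congruent to $\xi_{1,g}$.
\end{proof}

We conclude with an intrinsic form of the result. A smooth metric on a closed surface which is critical for one of the functionals $\lambda_j\cdot\Area$, $j\ge1$, is up to scale induced by a minimal immersion into a sphere, of area $\frac12\lambda_j\cdot\Area$ \cite{EI}. The dimension of that sphere is not prescribed. By Theorem \ref{least}, on the orientable surface of genus $g\ge g_1$ the least critical value of all these functionals is $2\Area(\xi_{1,g})$, and up to isometry and scale it is attained only by the metric of the Lawson surface.

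\end{document}
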